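# The Ample Cone of the Moduli Space of Stable Curves Depends on the Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for each prime $p$ and all sufficiently large $g$, the moduli space $\overline M_g$ carries a divisor which is ample in characteristic zero and is not nef in characteristic $p$. In genus zero, we show that nef thresholds in the two characteristics can differ by a power of the number of marked points. We also prove that every nef divisor on $\overline M_{0,r}$ over $\mathbb C$ extends to a nef divisor on $\overline M_g$ for large $g$.

**Contents**

§0. Introduction
§1. Blocks of Cubic Polynomials
§2. A Plurisubharmonic Potential
§3. Behavior along the Boundary
§4. Symmetric Divisors and Higher Genus

## §0. Introduction

Let $\overline M_{g,r}$ be the moduli space of stable $r$-pointed curves of genus $g$ over an algebraically closed field. By a *divisor* on it we mean a rational linear combination of $\lambda$, the $\psi$-classes and the boundary classes. These classes are defined over $\mathbb Z$, and they span the rational Picard group over $\mathbb C$ (cf. [AC]). Thus, one divisor can be considered in all characteristics at once.

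Mumford asked which divisors are ample. The F-conjecture proposed the answer: those which have positive degree on every one-dimensional boundary stratum (cf. [GKM], Conjecture (0.2)). This answer would have been the same in all characteristics. However, it has recently been disproved.

**Theorem (Alexeev).** *In every characteristic, the F-conjecture is false for $\overline M_{0,r}$ when $r$ is large.*

The case of characteristic zero is in [Alexeev1], and explicit counterexamples over finite fields are in [Alexeev2]. By specialization, a divisor which is nef in characteristic $p$ is nef in characteristic zero. The converse is the subject of the following question.

**Question 1.** Is the ample cone of $\overline M_g$, or of $\overline M_{g,r}$, independent of the characteristic?

The curves of [Alexeev2] do not lift to characteristic zero. This does not answer Question 1, because their numerical classes might still be limits of effective classes over $\mathbb C$. To exclude this, one must prove that some divisor is nef over $\mathbb C$ by an argument which fails modulo $p$. Criteria such as those of [Fedorchuk] cannot do so, since they hold in every characteristic. For cones of *effective* divisors, a difference between characteristics $0$ and $2$ was found in [DJ].

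Our main result answers Question 1 negatively, at every prime.

**Theorem 1 (Dependence on the Characteristic).** *Let $p$ be a prime number. For all sufficiently large $g$, there is a divisor on $\overline M_g$ which is ample in characteristic zero and is not nef in characteristic $p$. More generally, the same holds on $\overline M_{g,r}$ for all but finitely many pairs $(g,r)$.*

The starting point is a quantitative statement in genus zero.

**Theorem 2 (A Polynomial Gap).** *Let $q$ be a power of $p$, and set $n=q^4$. Let $\psi_\infty$ be the $\psi$-class of the last marked point on $\overline M_{0,n+1}$. There is an explicit nonnegative combination $E$ of boundary divisors such that:*

*(i) In characteristic zero, $\psi_\infty-E$ is nef.*

*(ii) In characteristic $p$, $s\psi_\infty-E$ is not nef for any rational $s\le 10^{-9}n^{1/16}$.*

To reach unpointed curves, we need to answer a second question, raised in the Remark following Theorem (0.8) of [GKM].

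**Question 2.** Map $\overline M_{0,r}$ to $\overline M_g$ by attaching fixed curves of suitable genera at the marked points. Is the pull-back surjective on nef cones?

Fedorchuk and Mellit [FM] proved the corresponding statement in genus zero for the cones cut out by the one-dimensional strata. By Alexeev's theorem, these are in general larger than the nef cones. We show that a modification of their construction works for the nef cones themselves.

**Theorem 3 (Extension of Nef Divisors).** *Let $r\geq 4$. For all sufficiently large $g$, there is an attaching map $\overline M_{0,r}\to\overline M_g$ such that, over $\mathbb C$, every nef divisor on $\overline M_{0,r}$ is the pull-back of a nef divisor on $\overline M_g$.*

Let us outline the proof of Theorem 2. We label the marked points by the polynomials of degree at most $3$ over $\mathbb F_q$. In characteristic $p$, evaluating these polynomials gives a rational curve along which $q^2$ large sets of marked points, called blocks, collide. Over $\mathbb C$, we attach to each small family of blocks a plurisubharmonic function of the configuration, by minimizing a convex function on a product of hyperbolic spaces. This is modeled on the Kempf–Ness function [KN] and uses the minimum principle of Kiselman and Loeb. We then minimize over all small families.

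A minimum of plurisubharmonic functions is usually not plurisubharmonic. The main point is that, near any complex configuration, only few blocks are close to colliding. Hence a single family computes the minimum locally. The resulting function defines a semipositive metric with bounded weights on a multiple of $\psi_\infty-E$.

In §1, we define $E$ and prove Theorem 2(ii). In §2, we construct the plurisubharmonic function. In §3, we determine its singularities and prove Theorem 2(i). In §4, we prove Theorems 3 and 1.

## §1. Blocks of Cubic Polynomials

Let $\Omega$ be the set of polynomials of degree $\le3$ in $\mathbb F_q[t]$, so that $|\Omega|=n$. Write $\mu$ for the uniform probability measure on $\Omega$, and $\mathbb E$ for the expectation. The random variables $i\mapsto i(t)$, for $t\in\mathbb F_q$, are uniformly distributed, and any four of them are independent.

**Definition 1.1.** A *block* is a set
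$$X_{t,c}=\{i\in\Omega\mid i(t)=c\},\qquad t,c\in\mathbb F_q .$$
For a block $X$, we write $\mathbb E_X$ and $\operatorname{Var}_X$ for the conditional expectation and variance on $X$. For a set $\mathcal A$ of blocks, $\nu_{\mathcal A}(i)$ denotes the number of members of $\mathcal A$ containing $i$.

There are $q^2$ blocks, each of measure $1/q$. Two distinct blocks are either disjoint or meet in a set of measure $1/q^2$. The function $\nu_{\mathcal A}$ is a sum of $q$ Bernoulli variables, one for each $t$, any four of which are independent. Its mean is $|\mathcal A|/q$.

We fix the following constants:
$$\theta=\frac1{10^4q},\quad w=100\,\theta,\quad \Lambda=\frac q\theta,\quad N=\lceil 4000\,q^{3/2}\rceil,\quad K=\lceil 10^5q^{3/4}\rceil,\quad M=2\Lambda K .$$
They satisfy
$$Mw=200\,qK\ge 9N,\qquad \Lambda K>2q^2. \tag{1.1}$$

**Lemma 1.2.** *Let $|\mathcal A|\le N$ and $X\in\mathcal A$. Then the conditional probability on $X$ of the event $\nu_{\mathcal A}>K$ is at most $\theta$.*

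*Proof.* On $X$, the function $\nu_{\mathcal A}-1$ is a sum of pairwise independent Bernoulli variables. Its mean and variance are at most $N/q\le4001q^{1/2}$. Since $K-1-N/q\ge K/2$, Chebyshev's inequality bounds the probability by $4N/(qK^2)<\theta$. ∎

For a vector-valued function $y$ on $\Omega$, set $\operatorname{Var}(y)=\mathbb E|y-\mathbb Ey|^2$.

**Lemma 1.3.** *Let $y$ be a map from $\Omega$ to the unit sphere of $\mathbb R^3$ with $\operatorname{Var}(y)\ge w/2$. Then at most $N/2$ blocks $X$ satisfy $\operatorname{Var}_X(y)\le6\theta$.*

*Proof.* Set $v=\operatorname{Var}(y)\geq 50\theta$ and $f=|y-\mathbb Ey|^2$, so that $0\le f\le4$. For distinct $t$, the spaces of mean-zero functions of $i(t)$ are orthogonal. Hence Bessel's inequality gives
$$\frac1q\sum_X|\mathbb E_Xy-\mathbb Ey|^2\le v .$$
So at most $4q$ blocks have $|\mathbb E_Xy-\mathbb Ey|^2>v/4$. Let $\mathcal B$ be the set of the other blocks with $\operatorname{Var}_X(y)\le6\theta$. For $X\in\mathcal B$, we have $\mathbb E_Xf\le6\theta+v/4\le v/2$.

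Set $m=|\mathcal B|/q$, suppose $m\ge1$, and let $P$ be the probability that $\nu_{\mathcal B}<3m/4$. Then
$$\frac{mv}2\ \ge\ \mathbb E(\nu_{\mathcal B}f)\ \ge\ \frac{3m}4\,(v-4P),$$
so that $P\ge v/12\ge4\theta$. On the other hand, $\mathbb E(\nu_{\mathcal B}-m)^4\le m+3m^2\le4m^2$, whence $P\le1024/m^2$. Thus $m\le16\,\theta^{-1/2}=1600\,q^{1/2}$, and this bound also holds if $m<1$. The number of blocks in question is therefore at most $4q+1600q^{3/2}\le N/2$. ∎

**Definition 1.4.** For $I\subset\Omega$, set
$$\alpha(I)=2M\bigl(w-\mu(\Omega\setminus I)\bigr),$$
$$\beta(I)=\max_{|\mathcal A|\le N}\Bigl\{\sum_{X\in\mathcal A}\bigl(1-4q\,\mu(X\setminus I)\bigr)-2\Lambda\,\mathbb E\bigl[1_{\Omega\setminus I}\cdot\min(K,\nu_{\mathcal A})\bigr]\Bigr\},$$
$$\sigma(I)=\max(\alpha(I),\beta(I)).$$

**Lemma 1.5.** *(i) We have $0\le\beta\le N$ and $\sigma(\Omega)=2Mw$.*

*(ii) We have $\sigma(I)=0$ if $|I|\le1$, and $\sigma(X)\ge1$ for every block $X$.*

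*(iii) For every $I$, we have $\alpha(I)+\beta(\Omega\setminus I)\le\sigma(I)$.*

*Proof.* Assertion (i) follows from the choice $\mathcal A=\emptyset$ and from (1.1).

If $\beta(J)>0$, then some block $X$ has $\mu(X\setminus J)<1/(4q)$, so that $\mu(J)>3/(4q)\ge2w$. In particular $|J|>1$. This gives the first part of (ii). For the second, take $\mathcal A=\{X\}$.

Assertion (iii) is clear if $\beta(\Omega\setminus I)=0$. Otherwise $\mu(\Omega\setminus I)>2w$, so that $\alpha(I)\le-2Mw\le-N$, and the left-hand side is $\le0$. ∎

Write $\overline M$ for the moduli space of stable rational curves marked by $\Omega\sqcup\{\infty\}$. Its boundary divisors $\Delta_I$ are indexed by the subsets $I\subset\Omega$ with $2\le|I|\le n-1$. Set
$$E=\frac1{\sigma(\Omega)}\sum_I\sigma(I)\Delta_I .$$

An interior point of $\overline M$ is a family $z=(z_i)_{i\in\Omega}$ of distinct points of the affine line, up to affine transformations. Regarding $z$ modulo translation and scaling, we obtain Kapranov's morphism
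$$\pi:\overline M\to\mathbb P^{n-2},\qquad\pi^*\mathcal O(1)=\psi_\infty$$
(cf. [Kapranov]). The following curve belongs to the general class of curves defined by sections of a line bundle, which is used in [Alexeev2], §2.3.

**Proposition 1.6.** *In characteristic $p$, let $C:\mathbb P^1\to\overline M$ be the extension of the map $t\mapsto(i(t))_{i\in\Omega}$. Then*
$$\psi_\infty\cdot C=3,\qquad E\cdot C\ge\frac{q^2}{\sigma(\Omega)}>3\cdot10^{-9}q^{1/4}.$$
*In particular, Theorem 2(ii) holds.*

*Proof.* The differences of the elements of $\Omega$ span all polynomials of degree $\le3$. Hence $\pi\circ C$ is a twisted cubic.

The curve meets the interior, so its intersection with each $\Delta_I$ is nonnegative. At $t\in\mathbb F_q$, the marked points with value $c$ are exactly those in $X_{t,c}$. Hence $C$ meets $\Delta_X$ for each of the $q^2$ blocks $X$. Now apply Lemma 1.5(ii), and note that $\sigma(\Omega)=400qK<10^8q^{7/4}$. ∎

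## §2. A Plurisubharmonic Potential

In this section and the next, the ground field is $\mathbb C$. Let $U\subset\mathbb C^\Omega$ be the set of families of distinct points.

Let $\mathbb H=\{(c,\rho)\mid c\in\mathbb C,\ \rho>0\}$ be hyperbolic $3$-space, with distance $d$. For $z\in U$, the Busemann functions of the boundary points $z_i$ and $\infty$ are
$$b_i(c,\rho)=\log\frac{|z_i-c|^2+\rho^2}{\rho},\qquad b_\infty(c,\rho)=-\log\rho .$$
They are $1$-Lipschitz and geodesically convex. Each is strictly convex along every geodesic which does not end at its boundary point.

We identify $\mathbb H$ with $SU(2)\backslash SL_2(\mathbb C)$ by
$$(c,\rho)\longmapsto\begin{pmatrix}\rho^{-1/2}&-c\rho^{-1/2}\\0&\rho^{1/2}\end{pmatrix}.$$
If $\gamma,\gamma'\in SL_2(\mathbb C)$ represent $x,x'\in\mathbb H$, then
$$b_i(x)=\log\Bigl\|\gamma\binom{z_i}1\Bigr\|^2,\qquad b_\infty(x)=\log\Bigl\|\gamma\binom10\Bigr\|^2,\qquad d(x,x')=\log\|\gamma\gamma'^{-1}\|^2, \tag{2.1}$$
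the last norm being the operator norm. Thus, all three functions are plurisubharmonic in $(z,\gamma,\gamma')$.

For $o,x\in\mathbb H$, set
$$Q_i(o,x)=d(o,x)+b_i(x)-b_i(o)\ \ge0 .$$
Parametrize the geodesic from $o$ to $x$ by arc length $u$. Let $\varphi_i(u)$ be the angle between its tangent vector and the direction of $z_i$. Then
$$Q_i(o,x)=\int_0^{d(o,x)}(1-\cos\varphi_i(u))\,du. \tag{2.2}$$
The integrand is either constant, equal to $0$ or $2$, or of the form $1+\tanh(u-u_0)$. In particular it is nondecreasing, and
$$\varphi_i(d(o,x))\le\pi/2\ \Longrightarrow\ Q_i(o,x)\le\log2. \tag{2.3}$$

**Definition 2.1.** Let $\mathcal A$ be a set of at most $N$ blocks. For $z\in U$, $o\in\mathbb H$ and $\mathbf x=(x_X)\in\mathbb H^{\mathcal A}$, set
$$F_{\mathcal A}(z;o,\mathbf x)=B(o)+\sum_{X\in\mathcal A}\bigl(2\,\mathbb E_XQ_i(o,x_X)-d(o,x_X)\bigr)+\Lambda\,\mathbb E\,T_i .$$
Here
$$B(o)=M\bigl(\mathbb E\,b_i(o)+(1-2w)\,b_\infty(o)\bigr),$$
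and $T_i$ is the sum of the $K$ largest of the numbers $Q_i(o,x_X)$ with $i\in X\in\mathcal A$. If there are fewer than $K$ such numbers, $T_i$ is the sum of all of them. Finally, set
$$\Phi_{\mathcal A}(z)=\inf_{o,\mathbf x}F_{\mathcal A}(z;o,\mathbf x),\qquad\Phi(z)=\min_{|\mathcal A|\le N}\Phi_{\mathcal A}(z).$$

A block $X$ with $x_X=o$ contributes nothing to $F_{\mathcal A}$. Hence $\Phi_{\mathcal A'}\le\Phi_{\mathcal A}$ whenever $\mathcal A\subset\mathcal A'$. Letting affine transformations act on $\mathbb H$, we also see that
$$\Phi(az+b)=\Phi(z)+2Mw\log|a|=\Phi(z)+\sigma(\Omega)\log|a|\qquad(a\in\mathbb C^\times,\ b\in\mathbb C). \tag{2.4}$$

**Lemma 2.2.** *(i) The pull-back of $F_{\mathcal A}$ to $U\times SL_2(\mathbb C)^{1+|\mathcal A|}$ is plurisubharmonic.*

*(ii) For fixed $z$, the function $F_{\mathcal A}$ is geodesically convex. It is strictly convex along every geodesic on which $o$ is not constant.*

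*(iii) We have $F_{\mathcal A}\to+\infty$ as $(o,\mathbf x)\to\infty$, locally uniformly in $z$.*

*Proof.* Rearranging the terms gives
$$\begin{aligned}F_{\mathcal A}={}&M(1-2w)\,b_\infty(o)+\mathbb E\bigl[(M-\Lambda K-2q\,\nu_{\mathcal A}(i))\,b_i(o)\bigr]\\&+\sum_{X\in\mathcal A}\bigl(d(o,x_X)+2\,\mathbb E_Xb_i(x_X)\bigr)+\Lambda\,\mathbb E\bigl[T_i+Kb_i(o)\bigr].\end{aligned}$$
The coefficient of $b_i(o)$ in the second term is positive, by $\nu_{\mathcal A}\le q$ and (1.1). Moreover,
$$T_i+Kb_i(o)=\max_{\mathcal C}\Bigl\{\sum_{X\in\mathcal C}\bigl(d(o,x_X)+b_i(x_X)\bigr)+(K-|\mathcal C|)\,b_i(o)\Bigr\},$$
where $\mathcal C$ runs over the sets of at most $K$ members of $\mathcal A$ containing $i$. So (i) follows from (2.1). Assertion (ii) follows in the same way, since $d$ is jointly convex and a geodesic cannot end at all the points $z_i$.

For (iii), fix $o_*\in\mathbb H$, and let $z$ vary in a compact subset of $U$. For any $x\in\mathbb H$, all but at most one of the $n+1$ Busemann functions are $\ge d(x,o_*)-O(1)$ at $x$. The remaining one is $\ge-d(x,o_*)-O(1)$. Since $1/n\le1-2w$ and $|X|\ge4$, we obtain
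$$B(o)\ge2Mw\,d(o,o_*)-O(1),\qquad\mathbb E_Xb_i(x)\ge\tfrac12d(x,o_*)-O(1).$$
Since $Q_i\geq 0$, the summand for $X$ in Definition 2.1 is at least $\mathbb E_X(b_i(x_X)-b_i(o))$. Therefore
$$F_{\mathcal A}\ge(2Mw-N)\,d(o,o_*)+\tfrac12\sum_Xd(x_X,o_*)-O(1),$$
and $2Mw>N$ by (1.1). ∎

Thus the infima in Definition 2.1 are attained, and $\Phi_{\mathcal A}$ and $\Phi$ are continuous. The next lemma is a case of the minimum principle of [Kiselman] and [Loeb]. We include a proof, since $F_{\mathcal A}$ is not smooth.

**Lemma 2.3.** *The function $\Phi_{\mathcal A}$ is plurisubharmonic on $U$.*

*Proof.* Let $\zeta\mapsto z(\zeta)$ be a holomorphic map from a neighborhood of the closed unit disc to $U$, and let $\varepsilon>0$. There is a smooth loop $\ell$ in $\mathbb H^{1+|\mathcal A|}$ such that the average of $F_{\mathcal A}(z(\zeta);\ell(\zeta))$ over $|\zeta|=1$ exceeds the average of $\Phi_{\mathcal A}(z(\zeta))$ by at most $\varepsilon$. Indeed, one can take $\ell$ constant and nearly minimizing on short arcs, and interpolate on much shorter arcs inside a fixed compact set.

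Every smooth loop in $SL_2(\mathbb C)$ is the product of a loop in $SU(2)$ and a loop which extends holomorphically to the disc ([PS], Theorem 8.1.1). Hence $\ell$ is represented by the boundary values of a holomorphic map $\gamma$ from the disc to $SL_2(\mathbb C)^{1+|\mathcal A|}$. By Lemma 2.2(i),
$$\Phi_{\mathcal A}(z(0))\le F_{\mathcal A}(z(0);\gamma(0))\le\frac1{2\pi}\int_0^{2\pi}\Phi_{\mathcal A}(z(e^{\sqrt{-1}s}))\,ds+\varepsilon .\qquad∎$$

**Definition 2.4.** A *minimizer* at $z$ is a triple $(\mathcal A,o,\mathbf x)$ with $|\mathcal A|\le N$ and $F_{\mathcal A}(z;o,\mathbf x)=\Phi(z)$. It is *reduced* if $x_X\ne o$ for all $X\in\mathcal A$.

Any minimizer becomes reduced once the blocks with $x_X=o$ are discarded. We write $y_i=y_i(z,o)$ for the unit tangent vector at $o$ pointing to $z_i$.

**Proposition 2.5.** *Let $(\mathcal A,o,\mathbf x)$ be a reduced minimizer at $z$. For $X\in\mathcal A$, let $\varphi_i^X$ be the angle $\varphi_i$ at the endpoint $x_X$ of the geodesic from $o$ to $x_X$. Then:*

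*(i) For each $X\in\mathcal A$, we have $\mathbb E_X(1-\cos\varphi^X_i)\le3\theta$ and $\operatorname{Var}_X(y)\le6\theta$.*

*(ii) We have $\operatorname{Var}(y)\ge w/2$.*

*(iii) If $X,Y\in\mathcal A$ intersect, there is $j\in\Omega$ with $Q_j(o,x_X)\le\log2$ and $Q_j(o,x_Y)\le\log2$.*

*Proof.* (i) Move $x_X$ toward $o$ at unit speed. By (2.2), each $Q_i(o,x_X)$ has initial derivative $-(1-\cos\varphi_i^X)\le0$. So the summand for $X$ in $F_{\mathcal A}$ has derivative at most $1$, and no $T_i$ increases. If $i\in X$ and $\nu_{\mathcal A}(i)\le K$, then $T_i$ has derivative exactly $-(1-\cos\varphi^X_i)$. Minimality gives
$$0\le1-\frac\Lambda q\,\mathbb E_X\bigl[1_{\nu_{\mathcal A}\le K}\,(1-\cos\varphi_i^X)\bigr].$$
Since $\Lambda/q=1/\theta$, the first inequality follows from Lemma 1.2.

Let $\eta_X$ be the unit tangent vector at $o$ pointing to $x_X$. The integrand in (2.2) is nondecreasing, so
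$$\mathbb E_X|y_i-\eta_X|^2=2\,\mathbb E_X(1-\cos\varphi_i(0))\le6\theta. \tag{2.5}$$
This implies the second inequality.

(ii) Let $\xi$ be a unit tangent vector at $o$, and set $s=\mathbb E|y_i-\xi|^2$. Move $o$ in the direction $\xi$, keeping $\mathbf x$ fixed.

The derivative of $b_i(o)$ is $-\langle\xi,y_i\rangle$. So the derivative of $B$ is at most $M(s/2-2w)$. The sum over $X$ in $F_{\mathcal A}$ is $3N$-Lipschitz in $o$. The derivative of $Q_i(o,x_X)$ is
$$\langle\xi,y_i\rangle-\langle\xi,\eta_X\rangle\le\tfrac12|\xi-\eta_X|^2\le|\xi-y_i|^2+|y_i-\eta_X|^2 .$$
Hence the right derivative of $T_i$ is at most
$$K|\xi-y_i|^2+\sum_{i\in X\in\mathcal A}|y_i-\eta_X|^2 .$$
By (2.5), the right derivative of $\Lambda\,\mathbb ET_i$ is then at most $\Lambda Ks+6N$.

Adding these bounds, we obtain $0\le M(s-2w)+9N$. Hence $s\ge w$ by (1.1). As $\xi$ is arbitrary, $1-|\mathbb Ey|\ge w/2$. Thus $\operatorname{Var}(y)=1-|\mathbb Ey|^2\ge w/2$.

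(iii) By (i), the proportion of $j\in X$ with $\varphi_j^X>\pi/2$ is at most $3\theta$, and similarly for $Y$. The set $X\cap Y$ occupies a proportion at least $1/q>6\theta$ of each of the two blocks. So some $j\in X\cap Y$ has both angles $\le\pi/2$. Now apply (2.3). ∎

The main result of this section is the following.

**Theorem 2.6.** *Every $z^0\in U$ has a neighborhood on which $\Phi=\Phi_{\mathcal A^0}$ for a single set $\mathcal A^0$ of at most $N/2$ blocks. In particular, $\Phi$ is plurisubharmonic.*

*Proof.* By Proposition 2.5(i)(ii) and Lemma 1.3, a reduced minimizer involves at most $N/2$ blocks.

Let $(\mathcal A,o,\mathbf x)$ and $(\mathcal A',o',\mathbf x')$ be reduced minimizers at $z^0$. Then $|\mathcal A\cup\mathcal A'|\le N$. Placing the additional points at $o$, respectively at $o'$, we obtain two minimum points of the function $F_{\mathcal A\cup\mathcal A'}(z^0;\cdot)$. By Lemma 2.2(ii), $o=o'$. Thus all minimizers at $z^0$ have the same point $o$, which we call $o^0$. Set
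$$\mathcal A^0=\{X\mid\operatorname{Var}_X\bigl(y(z^0,o^0)\bigr)\le6\theta\}.$$
By Proposition 2.5(ii) and Lemma 1.3, we have $|\mathcal A^0|\le N/2$.

We claim that $\mathcal A\subset\mathcal A^0$ for every reduced minimizer at a point $z$ sufficiently near $z^0$. Otherwise, there are points $z^k\to z^0$ and reduced minimizers $(\mathcal A,o^k,\mathbf x^k)$ at $z^k$, with one fixed $\mathcal A$ containing a block $X\notin\mathcal A^0$. By Lemma 2.2(iii), we may assume that $(o^k,\mathbf x^k)$ converges. The limit gives a minimizer at $z^0$, so $o^k\to o^0$. Passing to the limit in $\operatorname{Var}_X(y(z^k,o^k))\le6\theta$, we obtain $X\in\mathcal A^0$. This is a contradiction.

Thus, for $z$ near $z^0$, we have $\Phi(z)=\Phi_{\mathcal A}(z)\ge\Phi_{\mathcal A^0}(z)\ge\Phi(z)$. The last assertion follows from Lemma 2.3. ∎

**Remark 2.7.** The limit argument above is where the archimedean nature of $\mathbb C$ matters: the directions $y_i$ vary continuously with $(z,o)$. Over a non-archimedean field of characteristic $p$, the analogous statement fails along the curve of Proposition 1.6. At the Gauss point of the parameter line, each of $q$ tangent directions makes a different set of $q$ blocks start to collide.

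## §3. Behavior along the Boundary

We recall the local form of $\pi$ (cf. [Kapranov], [DP]). Let $P\in\overline M$, and let $\mathcal T$ be the set of $I$ with $P\in\Delta_I$. Any two members of $\mathcal T$ are nested or disjoint. On a small neighborhood $V$ of $P$, there are local equations $t_I$ of the divisors $\Delta_I$, and a holomorphic lift $z:V\to\mathbb C^\Omega$ of $\pi$, such that
$$z_i-z_j=u_{ij}\prod_{I\in\mathcal T,\ i,j\in I}t_I\qquad(i\ne j). \tag{3.1}$$
Here the $u_{ij}$ are bounded above and bounded away from zero. We may assume $|t_I|<1$, and we set $\ell_I=-\log|t_I|$.

All estimates below hold on the complement of the boundary in $V$. The implied constants depend only on $q$ and $V$.

**Lemma 3.1.** *If $\mathcal T=\{I\}$, then $\Phi(z)\le-\sigma(I)\ell_I+O(1)$.*

*Proof.* Choose $i_0\in I$. Set $x^0=(z_{i_0},1)$, $x^1=(z_{i_0},|t_I|)$ and $\ell=\ell_I$. Then $d(x^0,x^1)=b_\infty(x^1)=\ell$. Up to bounded errors, we have $b_i(x^0)=0$ for all $i$, and
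$$b_i(x^1)=-\ell\quad(i\in I),\qquad b_i(x^1)=\ell\quad(i\notin I).$$

The choice $\mathcal A=\emptyset$, $o=x^1$ gives the value $-\alpha(I)\ell+O(1)$.

Next, let $\mathcal A$ attain the maximum in the definition of $\beta(I)$. Take $o=x^0$, and $x_X=x^1$ for all $X\in\mathcal A$. Then $Q_i(o,x_X)=2\ell\cdot1_{i\notin I}+O(1)$, and the value is $-\beta(I)\ell+O(1)$. ∎

**Proposition 3.2.** *For every $P\in\overline M$, we have $\Phi(z)\ge-\sum_{I\in\mathcal T}\sigma(I)\ell_I-O(1)$.*

*Proof.* Let $(\mathcal A,o,\mathbf x)$ be a reduced minimizer at $z$.

*Step 1: Passage to a tree.* Let $Z\subset\mathbb C$ consist of the $z_i$ and the first coordinates of $o$ and of the $x_X$. For $c,c'\in Z$, let $\delta(c,c')$ be the minimum, over all chains in $Z$ from $c$ to $c'$, of the length of the longest step. Then $\delta$ is an ultrametric, and
$$|c-c'|/|Z|\le\delta(c,c')\le|c-c'|,\qquad|Z|\le n+N+1 .$$

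Let $\mathbb T$ be the quotient of $Z\times\mathbb R_{>0}$ which identifies $(c,\rho)$ with $(c',\rho)$ when $\delta(c,c')\le\rho$. It is a metric tree for the distance
$$2\log\max(\delta(c,c'),\rho,\rho')-\log(\rho\rho').$$
Its ends are $\infty$ and the points of $Z$. On $\mathbb T$, define
$$b_i(c,\rho)=2\log\max(\delta(z_i,c),\rho)-\log\rho,\qquad b_\infty(c,\rho)=-\log\rho .$$
These formulas agree with the hyperbolic ones up to $O(1)$. We may therefore regard $o$ and the $x_X$ as points of $\mathbb T$, and compute $F_{\mathcal A}$ and $Q_i$ there, with a bounded error.

For $s=(c,\rho)\in\mathbb T$, set $I_s=\{i\mid\delta(z_i,c)\le\rho\}$. Suppose $2\le|I|\le n-1$. The set $\{s\mid I_s=I\}$ has length
$$\max\Bigl(0,\ \log\frac{\delta(I,\Omega\setminus I)}{\operatorname{diam}_\delta(I)}\Bigr),$$
where $I$ is identified with $\{z_i\}_{i\in I}$. By (3.1), this length is $\ell_I+O(1)$ if $I\in\mathcal T$, and $O(1)$ otherwise. By Lemma 1.5(ii), it thus suffices to prove
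$$F_{\mathcal A}\ge-\int_{I_s\ne\Omega}\sigma(I_s)\,ds-O(1). \tag{3.2}$$

*Step 2: The term $B$.* Let $s_0$ be the lowest point with $I_{s_0}=\Omega$. By (3.1), $B(s_0)=O(1)$. When a point descends through $s$, away from $\infty$, the function $B$ changes at the rate
$$M\bigl(2\mu(\Omega\setminus I_s)-1+(1-2w)\bigr)=-\alpha(I_s).$$
The path from $s_0$ to $o$ ascends along a segment $L^+$ and then descends along a segment $L^-$; either may be a single point. Hence
$$B(o)=\sigma(\Omega)\,|L^+|-\int_{L^-}\alpha(I_s)\,ds+O(1), \tag{3.3}$$
where $|L^+|$ denotes the length.

*Step 3: The remaining terms.* For a point $s\ne o$ which is not a vertex, let $J_s$ be the set of $i$ such that $s$ separates $o$ from the end $z_i$. Let $\mathcal A_s$ be the set of $X\in\mathcal A$ with $s\in[o,x_X]$. On the tree, we have
$$Q_i(o,x_X)=2\int_{[o,x_X]}1_{i\notin J_s}\,ds .$$
Consequently,
$$2\,\mathbb E_XQ_i(o,x_X)-d(o,x_X)=\int_{[o,x_X]}\bigl(4q\,\mu(X\setminus J_s)-1\bigr)\,ds. \tag{3.4}$$

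We claim that
$$T_i=2\int_{\mathbb T}1_{i\notin J_s}\min(K,\nu_{\mathcal A_s}(i))\,ds+O(1). \tag{3.5}$$
We may assume that some block of $\mathcal A$ contains $i$. Among these blocks, choose $Y$ with $x_Y$ farthest from $o$, and let $X$ be any other one. By Proposition 2.5(iii), both $x_X$ and $x_Y$ lie within $O(1)$ of one ray $[o,z_j)$. So $x_X$ lies within $O(1)$ of $[o,x_Y]$.

Moving each such $x_X$ onto $[o,x_Y]$ changes both sides of (3.5) by $O(1)$. Once all these points lie on one segment issuing from $o$, the $K$ largest values of $Q_i$ are taken at the $K$ farthest points. Then (3.5) holds without an error term. This proves the claim.

Since $|\mathcal A_s|\le N$, formulas (3.4) and (3.5) and the definition of $\beta$ give
$$F_{\mathcal A}-B(o)\ge-\int_{\mathbb T}\beta(J_s)\,ds-O(1). \tag{3.6}$$

*Step 4: Conclusion.* We have $J_s=\Omega\setminus I_s$ on the ray $[o,\infty)$, and $J_s=I_s$ elsewhere. Add (3.3) and (3.6). Up to finitely many points, the tree splits into the following four parts.

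- On $L^+$, we have $J_s=\Omega$. The contribution is $(\sigma(\Omega)-\beta(\Omega))|L^+|\ge0$.
- On the ray above $L^+$, we have $J_s=\emptyset$. The contribution is zero.
- On $L^-$, the integrand is $-\alpha(I_s)-\beta(\Omega\setminus I_s)$. This is at least $-\sigma(I_s)$, by Lemma 1.5(iii).
- Elsewhere, the integrand is $-\beta(I_s)\ge-\sigma(I_s)$.

The last two parts form the set where $I_s\ne\Omega$. This proves (3.2). ∎

*Proof of Theorem 2.* Assertion (ii) is Proposition 1.6. Nefness is unaffected by extension of algebraically closed fields, so it suffices to prove (i) over $\mathbb C$. Set
$$D=\sigma(\Omega)(\psi_\infty-E).$$
On each neighborhood $V$ as above, consider the function
$$\phi_V=\Phi(z)-\sum_{I\in\mathcal T}\sigma(I)\log|t_I| .$$
By (2.4), the $\phi_V$ are the local weights of a metric on the $\mathbb Q$-line bundle $D$ over the interior of $\overline M$. They are plurisubharmonic there, by Theorem 2.6.

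By Lemma 3.1, they are locally bounded above near the smooth points of the boundary. So they extend plurisubharmonically across those points. They then extend across the singular locus of the boundary, which has codimension at least $2$ (cf. [GR]). By Proposition 3.2, the extensions are locally bounded below.

Thus $D$ has a metric with locally bounded plurisubharmonic weights on all of $\overline M$. Its pull-back to the normalization of any curve, including a curve in the boundary, has locally bounded subharmonic weights. Hence $D$ has nonnegative degree on every curve. ∎

**Remark 3.3.** For $q\ge10^{36}$, the divisor $\psi_\infty-E$ is negative on the curve $C$ of Proposition 1.6. So the class of $C$ lies outside the closed cone of curves in characteristic zero. In particular, no multiple of this class is represented by an effective curve over $\mathbb C$. We have not tried to optimize the constant or the exponent in Theorem 2.

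## §4. Symmetric Divisors and Higher Genus

Let $R$ be a finite set with $|R|\ge4$. A *split* is a partition $R=I\sqcup I^c$ with both sides of size at least $2$. Let $f$ be a rational-valued function on the subsets of $R$ with $f(\emptyset)=0$ and $f(I)=f(I^c)$. Set
$$D(f)=\sum_{a\in R}f(\{a\})\,\psi_a-\sum_{\{I,I^c\}}f(I)\,\Delta_I$$
on $\overline M_{0,R}$, the second sum being over splits. Every divisor has this form. We call a curve *interior* if it is not contained in the boundary.

We use the following standard facts (cf. [Keel], [AC], and [FM], §2).

**(F1)** If $f(I)=\sum_{a\in I,\,b\notin I}w_{ab}$ for a symmetric system of numbers $w_{ab}$, then $D(f)=0$. We call such an $f$ a *cut function*.

**(F2)** A partition of $R$ into parts indexed by $R'$ defines an *attaching map* $\overline M_{0,R'}\to\overline M_{0,R}$, by gluing on fixed maximally degenerate trees. The pull-back of $D(f)$ is obtained by evaluating $f$ on unions of parts.

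**(F3)** For $S\subset R$, the pull-back of $D(f)$ under the forgetful map $\overline M_{0,R}\to\overline M_{0,S}$ is $D(I\mapsto f(I\cap S))$. A function of $I\cap S$ with $|S|\le3$ gives the zero divisor.

**(F4)** For distinct $a,b,c,d\in R$, the sum of the $\Delta_I$ which divide these four elements as $ab|cd$ is equivalent to the corresponding sum for $ac|bd$.

**(F5)** A divisor is nef if its pull-back under every attaching map, including the identity, is nonnegative on interior curves ([GKM], Corollary (1.2)).

In the rest of this section, $\Omega$ is an arbitrary set with at least three elements. Let $D$ be a nef divisor on $\overline M_{0,\Omega\sqcup\{\infty\}}$. Write $D=D(\tau)$, where $\tau$ is determined by its values on the subsets of $\Omega$.

Following [FM], choose distinct primes $p_i$ for $i\in\Omega$, and set $G=\prod_i\mathbb Z/p_i$, a cyclic group generated by $(1,\dots,1)$. For $k\in G$, let $\operatorname{supp}k=\{i\mid k_i\ne0\}$. Define even functions on $G$ by
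$$u(k)=\tau(\operatorname{supp}k),\qquad v(k)=\#\bigl\{\{i,j\}\subset\Omega\ \big|\ i\ne j,\ \{i,j\}\cap\operatorname{supp}k\ne\emptyset\bigr\}.$$
The function $u$, and the use of pairs of coordinates, are taken from [FM]. The function $v$ replaces their "supertotal function".

A *labeling* is a family $(k_a)_{a\in R}$ in $G$ with sum zero. Set $k_I=\sum_{a\in I}k_a$. A labeling defines the divisors
$$D_u=D(I\mapsto u(k_I)),\qquad D_v=D(I\mapsto v(k_I)).$$

**Proposition 4.1.** *For each labeling, and all sufficiently large $A$, the divisor $D_u+AD_v$ is nonnegative on interior curves.*

*Proof.* By (F3), we may discard the elements $a$ with $k_a=0$, and assume that at least four elements remain. Set
$$S_i=\{a\mid i\in\operatorname{supp}k_a\},\qquad S_{ij}=S_i\cup S_j .$$
The sets $S_i$ cover $R$. None has exactly one element, since the labels sum to zero.

*Step 1: The divisor $D_v$.* Fix a pair $\{i,j\}$ with $S=S_{ij}$ nonempty. Its contribution to $v(k_I)$ is a function $e(I)\in\{0,1\}$. Consider the cut function
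$$e'(I)=\frac{|I\cap S|\,|S\setminus I|}{|S|-1}.$$
If one of $I\cap S$ and $S\setminus I$ has at most one element, then $e'(I)=e(I)$. Otherwise $e'(I)>1\ge e(I)$. By (F1), $D(e)=\sum(e'(I)-e(I))\Delta_I$. Summing over all pairs, we obtain
$$D_v=\sum c_I\Delta_I,\qquad c_I\ge0 .$$
Here $c_I>0$ exactly when $I$ divides some four elements of some $S_{ij}$ evenly, that is, two against two.

*Step 2: The case of a star.* Suppose that all nonempty $S_i$ are pairs containing one element $a_0$. Then $|S_{ij}|\le3$ for all $i,j$, so $D_v=0$. The supports of the $k_a$ with $a\ne a_0$ are nonempty and disjoint. For $a_0\notin I$, we have
$$u(k_I)=\tau\Bigl(\bigcup_{a\in I}\operatorname{supp}k_a\Bigr).$$
By (F2), $D_u$ is the pull-back of $D$ under an attaching map. Hence it is nef.

*Step 3: The other cases.* Let $\mathcal Q$ be the closed cone of numerical curve classes $\gamma$ with $\Delta_I\cdot\gamma\ge0$ for all splits. It contains the classes of interior curves. By compactness of the unit sphere in $\mathcal Q$, it suffices to prove that $D_v$ is positive on $\mathcal Q\setminus\{0\}$. So let $\gamma\in\mathcal Q$ satisfy $D_v\cdot\gamma=0$.

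Call a split *active* if $\Delta_I\cdot\gamma>0$. Call a four-element set *quiet* if no active split divides it evenly. By Step 1, every four-element subset of an $S_{ij}$ is quiet. We make two observations about a three-element set $T=\{a,b,c\}$.

(a) *If $T\cup\{x\}$ and $T\cup\{y\}$ are quiet, with $x\ne y$, then all four-element subsets of $T\cup\{x,y\}$ are quiet.*

Indeed, suppose that $\{a,b,x,y\}$ is not quiet. By (F4), some active split divides it as $ax|by$. Depending on the side containing $c$, this split induces $ac|by$ or $ax|bc$. Both are excluded.

(b) *If $T\cup\{x\}$ is quiet for all $x\notin T$, then $\gamma=0$.*

Indeed, an active split would have a side containing at most one element of $T$. If that side contains exactly one, the split divides some $T\cup\{x\}$ evenly. If it contains none, the split induces $xy|ab$ for some $x,y$, contrary to (a). So no split is active. Since the boundary divisors span the Picard group, $\gamma=0$.

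It remains to find $T$ as in (b). If some $S_i$ has at least three elements, take $T\subset S_i$. Then each $T\cup\{x\}$ lies in some $S_{ij}$.

Otherwise, the nonempty $S_i$ are the edges of a graph on $R$ without isolated vertices. This graph has at least four vertices and is not a star. Hence it has two disjoint edges $\{a,b\}$ and $\{c,d\}$. The union of any two disjoint edges is quiet. Take $T=\{a,b,c\}$. Let $x\notin\{a,b,c,d\}$, and choose an edge $\{x,y\}$.

If $y\in\{a,b\}$, apply (a) to the triple $\{y,c,d\}$. It shows that $T\cup\{x\}$ is quiet. If $y\in\{c,d\}$, use the triple $\{y,a,b\}$ in the same way.

Finally, let $y\notin\{a,b,c,d\}$, and suppose that an active split divides $T\cup\{x\}$ evenly. Since $\{a,b,c,d\}$ is quiet, the side containing $x$ contains exactly one of $a,b,c,d$. So the split cuts one of the edges $\{a,b\}$, $\{c,d\}$, while the other lies on the side opposite to $x$. If $y$ is on the side of $x$, the split divides evenly the union of $\{x,y\}$ with the uncut edge. If not, it divides evenly the union of $\{x,y\}$ with the cut edge. Both unions are quiet, which is a contradiction. ∎

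Choose positive integers $d_i$ whose images in $G$ are the standard basis vectors.

**Theorem 4.2 (Symmetrization).** *Let $m\ge2\sum_id_i$, and let*
$$\iota:\overline M_{0,\Omega\sqcup\{\infty\}}\to\overline M_{0,m}$$
*be an attaching map with parts of sizes $d_i$ ($i\in\Omega$) and $m-\sum_id_i$. Then every nef divisor $D$ on the source is of the form $\iota^*D'$, where $D'$ is nef and $S_m$-invariant.*

*Proof.* There are finitely many labelings with $|R|\le m$, up to isomorphism. Choose $A$ such that Proposition 4.1 holds for all of them, and set $h=u+Av$. We evaluate $h$ on integers through $\mathbb Z\to G$. Write $\|k\|=\min(k,m-k)$, and set
$$f(k)=h(\|k\|)-A'\|k\|,\qquad D'=D\bigl(I\mapsto f(|I|)\bigr),$$
where $A'$ is large. The second term of $f$ corresponds to a GIT polarization (cf. [AS]).

We verify (F5). Consider an attaching map with parts of sizes $k_a$, for $a\in R$.

First, suppose $k_{a_0}\ge m/2$ for some $a_0$. For $a_0\notin I$, we have $\|k_I\|=k_I$. So the second term of $f$ gives a cut function, and contributes zero. The first term gives $D_u+AD_v$, for the labeling which assigns to each $a\ne a_0$ the image of $k_a$ in $G$. This is nonnegative on interior curves.

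Next, suppose $k_a<m/2$ for all $a$. The cone in $\mathbb R^R$ spanned by the sums of two distinct basis vectors is defined by the inequalities $0\le k_a\le\frac12\sum_bk_b$. Our vector lies in its interior. Hence there are rational numbers $w_{ab}=w_{ba}>0$ with $\sum_{b\ne a}w_{ab}=k_a$. The associated cut function agrees with $\|k_I\|$ on singletons, and is strictly smaller on every split. By (F1), $D(I\mapsto-\|k_I\|)$ is a combination of all the boundary divisors with strictly positive coefficients. Thus, for large $A'$, the pull-back of $D'$ is an effective combination of boundary divisors.

Only finitely many attaching maps need be considered, so one $A'$ works for all. Hence $D'$ is nef.

Finally, the map $\iota$ falls under the first case, and its labeling is a star as in Step 2 above. Therefore $\iota^*D'=D_u=D$. ∎

We now use the following result ([GKM], Theorem (0.7)). Let
$$\overline M_{0,g+r}/S_g\to\overline M_{g,r}$$
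be the *flag map*, which attaches a fixed nodal rational curve of arithmetic genus one at each of the first $g$ marked points. Then, over $\mathbb C$, every nef line bundle on the source is the pull-back of a nef line bundle on the target.

*Proof of Theorem 3.* Apply Theorem 4.2 with $m=g$. The divisor $D'$ descends to a nef class on $\overline M_{0,g}/S_g$. By the result just quoted, it is the pull-back of a nef divisor on $\overline M_g$. The composite of $\iota$ with the flag map is the required attaching map. ∎

*Proof of Theorem 1.* Choose a power $q\ge10^{36}$ of $p$, and set $n=q^4$. By Theorem 2, the divisor $D=\psi_\infty-E$ on $\overline M_{0,n+1}$ is nef in characteristic zero, and is not nef in characteristic $p$.

By Theorem 3, there is $g_0$ such that, for $g\ge g_0$, the divisor $D$ is the pull-back of a nef divisor $D''$ on $\overline M_g$ over $\mathbb C$. The attaching map and the class $D''$ are defined over $\mathbb Z$. The Picard group of $\overline M_{0,n+1}$ is the same in all fibers over $\operatorname{Spec}\mathbb Z$. So the pull-back of $D''$ equals $D$ in characteristic $p$ as well. Hence $D''$ is not nef in characteristic $p$.

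For $g\ge g_0$ and any $r$, pull $D''$ back to $\overline M_{g,r}$. The result is nef over $\mathbb C$. It is not nef in characteristic $p$, since the forgetful map is surjective.

For $r\ge n+1$ and any $g$, pull $D$ back to $\overline M_{0,g+r}$ by forgetting all but $n+1$ of the last $r$ points. This gives an $S_g$-invariant divisor which is nef over $\mathbb C$ and is not nef in characteristic $p$. If $g>0$, extend it over $\mathbb C$ to a nef divisor on $\overline M_{g,r}$ by [GKM], Theorem (0.7). As before, the extension is not nef in characteristic $p$.

These two cases cover all but finitely many $(g,r)$. In each case, add a small positive multiple of a divisor which is ample over $\mathbb C$. The sum is ample in characteristic zero, and still has negative degree on some curve in characteristic $p$. ∎

**Remark 4.3.** Ampleness is an open condition on $\operatorname{Spec}\mathbb Z$. So the divisor of Theorem 1 is also ample in all sufficiently large characteristics. Thus, for large $g$, the ample cone of $\overline M_g$ differs between two positive characteristics as well. Our bound $g_0$ is enormous, and we do not know the smallest genus in which the dependence occurs.

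## References

[AC] Arbarello, E. and Cornalba, M., Calculating cohomology groups of moduli spaces of curves via algebraic geometry, Publ. Math. IHÉS 88 (1998), 97–127.

[Alexeev1] Alexeev, V., The F-conjecture is false, preprint, arXiv:2612.44920.

[Alexeev2] ———, Counterexamples to the F-conjecture in positive characteristic, preprint, arXiv:2612.44928.

[AS] Alexeev, V. and Swinarski, D., Nef divisors on $\overline M_{0,n}$ from GIT, arXiv:0812.0778.

[DJ] Dutour Sikirić, M. and Jovinelly, E., Extreme divisors on $\overline M_{0,7}$ and differences over characteristic 2, arXiv:2203.13917.

[DP] De Concini, C. and Procesi, C., Wonderful models of subspace arrangements, Selecta Math. 1 (1995), 459–494.

[Fedorchuk] Fedorchuk, M., Semiampleness criteria for divisors on $\overline M_{0,n}$, arXiv:1407.7839.

[FM] Fedorchuk, M. and Mellit, A., Symmetric and non-symmetric F-conjectures are equivalent, arXiv:2507.12434.

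[GKM] Gibney, A., Keel, S. and Morrison, I., Towards the ample cone of $\overline M_{g,n}$, J. Amer. Math. Soc. 15 (2002), 273–294.

[GR] Grauert, H. and Remmert, R., Plurisubharmonische Funktionen in komplexen Räumen, Math. Z. 65 (1956), 175–194.

[Kapranov] Kapranov, M., Veronese curves and Grothendieck–Knudsen moduli space $\overline M_{0,n}$, J. Algebraic Geom. 2 (1993), 239–262.

[Keel] Keel, S., Intersection theory of moduli space of stable $n$-pointed curves of genus zero, Trans. Amer. Math. Soc. 330 (1992), 545–574.

[Kiselman] Kiselman, C. O., The partial Legendre transformation for plurisubharmonic functions, Invent. Math. 49 (1978), 137–148.

[KN] Kempf, G. and Ness, L., The length of vectors in representation spaces, in Algebraic Geometry (Copenhagen, 1978), Lecture Notes in Math. 732, Springer, 1979, 233–243.

[Loeb] Loeb, J.-J., Action d'une forme réelle d'un groupe de Lie complexe sur les fonctions plurisousharmoniques, Ann. Inst. Fourier 35 (1985), no. 4, 59–97.

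[PS] Pressley, A. and Segal, G., Loop Groups, Oxford University Press, 1986.
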